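\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\bs}{\backslash}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\pol}{\mathrm{pol}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ind}{Ind}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
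\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Super-reflexive higher property T]{Super-reflexive higher property~T and the spectral gap conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22D10, 22E40; Secondary 20J06, 20F65, 46B20}
\keywords{higher property T, group cohomology, lattices, spectral gap}

\begin{abstract}
We prove that a lattice in a simple group over an arbitrary local field has no cohomology below the rank with coefficients in a super-reflexive isometric representation without invariant vectors. We then consider irreducible lattices in products. In characteristic zero, their unitary cohomology below the rank comes from the ambient group. This contains Shalom's spectral gap conjecture and gives property~$\tau$. The same holds for super-reflexive coefficients if at most one factor has rank one, and it can fail otherwise.
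\end{abstract}
\maketitle

\section{Introduction}

This paper has two aims: to extend higher property~T to all super-reflexive Banach spaces and all local fields, and to determine what becomes of it for irreducible lattices in products.

\begin{convention}\label{conv}
Throughout, $G=\prod_{s\in S}G_s$ is a finite product of \emph{factors} $G_s=\mathbf G_s(F_s)$. Here $F_s$ is a local field and $\mathbf G_s$ is a simply connected, absolutely almost simple, isotropic $F_s$-group. The \emph{rank} $r$ of $G$ is the sum of the $F_s$-ranks. A lattice $\Gamma<G$ is \emph{irreducible} if $\Gamma G_s$ is dense in $G$ for every $s$. A \emph{super-reflexive module} is a super-reflexive complex Banach space with a strongly continuous action by linear isometries. Cohomology of $G$ is continuous cohomology.
\end{convention}

Bader and Sauer showed that a lattice in a simple group of rank $r$ in characteristic zero has property $(T_{r-1})$: its cohomology vanishes in degrees below $r$ for all unitary representations without invariant vectors \cite{BS23}, \cite[Theorem~1]{BS25}. Our first result removes the assumption on the characteristic and proves their Conjecture~7 in \cite{BS25}.

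\begin{theorem}\label{thm:simple}
Let $G$ be a simple group of rank $r$ over a local field of any characteristic, let $\Gamma<G$ be a lattice, and let $V$ be a super-reflexive $\Gamma$-module. If $V^\Gamma=0$, then
\[ H^j(\Gamma,V)=0\quad\text{for every } j<r. \]
If the field is non-archimedean, this holds for $0<j<r$ without the assumption $V^\Gamma=0$.
\end{theorem}

The case $j=1$ was conjectured in \cite{BFGM} and is due to Lafforgue, Liao, Oppenheim and de Laat--de la Salle \cite{Laf,Liao,Opp,dLdlS}. We use it as an input. In higher degrees and characteristic zero, $L^p$-spaces were treated by Bader--Bader--Bader--Sauer \cite{BBBS}. In \cite[\S3.1]{BS25}, non-commutative $L^p$-spaces and renormed Hilbert spaces are announced as well, and the general case is reduced to a conjecture on rank one subgroups. Our proof bypasses that conjecture and does not decide it.

\begin{remark}
The range is optimal, as $H^r(\Gamma,\ell^p\Gamma)\ne0$ for cocompact $\Gamma$ and large $p$; see \cite{BR} and \cite[\S3.2]{BS25}. The theorem also covers lattices in connected simple Lie groups with finite center, because $H^j(\Gamma,V)=H^j(\Gamma/Z,V^Z)$ for a finite normal subgroup $Z$.
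\end{remark}

For products, \cite[Conjecture~8]{BS25} predicts that the conclusion of the next theorem holds for all $G$ and all super-reflexive $V$.

\begin{theorem}\label{thm:semisimple}
Let $\Gamma<G$ be an irreducible lattice, $r\geq2$, and let $V$ be a super-reflexive $\Gamma$-module. Assume one of the following.
\begin{enumerate}[\upshape(a)]
\item No factor of $G$ has rank one.
\item The characteristic is zero and at most one factor has rank one.
\item The characteristic is zero and $V$ is unitary.
\end{enumerate}
Then there is a closed submodule $V_0\subset V$ on which the $\Gamma$-action extends to a continuous representation of $G$, unitary in case \textup{(c)}, such that restriction and inclusion induce isomorphisms
\[ H^j(G,V_0)\cong H^j(\Gamma,V_0)\cong H^j(\Gamma,V)\quad\text{for every } j<r. \]
\end{theorem}

Case (c) was known for Lie groups when $G$ has property~T or $V$ is the restriction of a $G$-representation \cite[Theorems C and~D]{BS23}. In degree one it is Shalom's spectral gap conjecture \cite[\S3.4.1]{BS25}, which we state together with a companion result.

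\begin{theorem}\label{thm:gap}
Let $\Gamma<G$ be an irreducible lattice in characteristic zero, $r\geq2$.
\begin{enumerate}
\item A unitary $\Gamma$-representation with almost invariant vectors has a non-zero subrepresentation that extends to $G$.
\item Every factor of $G$ has a spectral gap on $\bigoplus_{\Gamma'}L^2_0(\Gamma'\bs G)$, where $\Gamma'$ runs over all subgroups of finite index in $\Gamma$. In particular, $\Gamma$ has property~$\tau$.
\end{enumerate}
\end{theorem}

Part (2) confirms a conjecture of Lubotzky without using the congruence subgroup property. It applies, for example, to cocompact lattices in $\SL_2(\bbR)\times\SL_2(\bbR)$; compare \cite{KS}. Further consequences of (1), among them Connes' character rigidity conjecture and Cornulier's conjecture on coamenable subgroups, are derived in \cite[\S3.4.1]{BS25}. The closest earlier results are the spectral gap theorem of Bader--Gelander--Levit \cite{BGL}, character rigidity for non-uniform lattices \cite{DGGHL}, and the Stuck--Zimmer theorem for lattices in Lie groups by Machado--Yifrach \cite{MY}.

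The extra assumptions in (b) and (c) cannot both be dropped. So \cite[Conjecture~8]{BS25} is false in its full generality.

\begin{theorem}\label{thm:counter}
Let $G=\SL_2(\bbQ_p)\times\SL_2(\bbQ_\ell)$ with $p\ne\ell$. There are an irreducible lattice $\Gamma<G$ and a super-reflexive $\Gamma$-module $V$, isomorphic to a Hilbert space, such that $H^1(\Gamma,V)\neq0$ and the $\Gamma$-action does not extend to a continuous representation of $G$ on any non-zero closed submodule.
\end{theorem}

The strong spectral gap conjecture, proposed in \cite{BS25} as a route to (c), also fails; see Remark~\ref{rem:SSG}. To handle non-uniform lattices we prove the following.

\begin{theorem}\label{thm:filling}
Let $\Gamma<G$ be an irreducible lattice, $r\geq2$. Assume that the characteristic is zero or that no factor has rank one. Then $\Gamma$ is of type $FP_{r-1}$, and its integral homological filling functions are polynomial in degrees $2,\dots,r-1$.
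\end{theorem}

For Lie groups this is due to Leuzinger--Young \cite{LY}, with sharp exponents. Smaller ranges in the $S$-arithmetic case were obtained in \cite{BEW,SW}. The finiteness statement is not new; see \cite{BKW} for positive characteristic. We leave Theorems \ref{thm:semisimple}--\ref{thm:gap} and~\ref{thm:filling} open for groups of positive characteristic with a factor of rank one.

Here is an outline. In \S\ref{sec:G} we prove vanishing for $G$ by coning simplices off to the Tits building. Decay of matrix coefficients lets us sum a cocycle over these infinite cones. Vanishing is deduced from decay for admissible representations in \cite{BW}, and the Tits building is used for bounded cohomology in \cite{Mon}. In \S\ref{sec:lattices} we choose the cones generically so that they avoid the cusps. This idea comes from \cite{LY}, and the passage through polynomial cohomology comes from \cite{BS23}. Section~\ref{sec:gap} is independent of these constructions. Its key point is that a function which is almost invariant under one factor cannot concentrate on small subsets of $\Gamma\bs G$. This allows us to restrict a mixing estimate for another factor from $\Gamma\bs G\times\Gamma\bs G$ to the diagonal. The final comparison of decay rates is in the spirit of Cowling--Steger \cite{CS}. The proofs are assembled in \S\ref{sec:proofs}, and \S\ref{sec:counter} contains the counterexamples.

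\section{Super-reflexive representations of semisimple groups}\label{sec:G}

\subsection{Setting}\label{subsec:setting}
The letters $C,c$ denote positive constants that may change from line to line. Embed each $G_s$ in some $\SL_N(F_s)$ so that a maximal split torus is diagonal. Let $\|\cdot\|$ be the largest row sum of absolute values, over all factors. Put
\[ |g|=\log\max(\|g\|,\|g^{-1}\|),\qquad d(g,g')=|g^{-1}g'|. \]
Balls for this pseudo-metric are compact and have at most exponential volume. It is quasi-isometric to the CAT(0) product of symmetric spaces and buildings on which $G$ acts properly and cocompactly.

Let $P,P^-$ be opposite minimal parabolic subgroups containing the torus. Let $P_1,\dots,P_r\supset P$ be the maximal parabolic subgroups, with unipotent radicals $N_i$ and opposite radicals $N_i^-$. Put $P_I=\bigcap_{i\in I}P_i$. Choose $a_i$ in the split torus so that the $i$-th simple root has absolute value $>1$ on $a_i$ and the other simple roots are trivial on it. For $n\in\bbN^r$ write $a^n=\prod a_i^{n_i}$ and $|n|=\max n_i$. Then $c|n|\le|a^n|\le C|n|$. We use the following standard facts \cite[Chapter~I]{Mar}.

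There is a compact set $K=\prod K_s\ni 1$ with $G=KP=K\{a^n\mid n\in\bbN^r\}K$. The groups $N_i$ and $N_i^-$ generate the factor that contains them. Every $g$ close to $1$ is a product $q^-q$ with $q^-\in P^-$, $q\in P$ and $\|q^--1\|,\|q-1\|\le C\|g-1\|$. Since conjugation by $a^n$ rescales matrix entries,
\begin{equation}\label{eq:contract}
\begin{aligned}
\|a^{-n}pa^n-1\|&\le\|p-1\| &&\text{for } p\in P_{\supp n},\\
\|a^{-n}ua^n-1\|&\le e^{-cn_i}\|u-1\| &&\text{for } u\in N_i.
\end{aligned}
\end{equation}
The symmetric estimates hold for the opposite groups.

A super-reflexive module has an equivalent invariant norm that is uniformly convex and uniformly smooth \cite[Proposition~2.3]{BFGM}. We always use such a norm. A group has a \emph{spectral gap} on a module if there are no almost invariant unit vectors. By the open mapping theorem, this holds if $H^0$ and $H^1$ vanish. The degree one theorem of \cite{Laf,Liao,Opp,dLdlS} therefore gives the following.

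\begin{theorem}\label{thm:degone}
A factor of rank at least two has a spectral gap on every super-reflexive module in which it has no non-zero invariant vector.
\end{theorem}

\subsection{Decay of matrix coefficients}
A \emph{test function} on $G$ is a compactly supported function that is Lipschitz for $\|\cdot\|$. A family of test functions is \emph{bounded} if their supports, values and Lipschitz constants are. For a vector $w$ in a module $(\pi,W)$ put
\[ \|w\|_{\Lip}=\|w\|+\sup_{u\ne1}\frac{\|\pi(u)w-w\|}{\|u-1\|}. \]

\begin{lemma}\label{lem:decay}
Let $W$ be a super-reflexive $G$-module on which every factor has a spectral gap. Then, uniformly for $f$ in a bounded family of test functions,
\[ \|\pi(f)\pi(g)w\|\le Ce^{-c\sqrt{|g|}}\,\|w\|_{\Lip}\qquad(g\in G,\ w\in W). \]
\end{lemma}

\begin{proof}
We may assume that $g=a^n$ and that $|n|=n_i$ is large. By Baire's theorem, a compact subset of the factor generated by $N_i$ and $N_i^-$ lies in a bounded power of $Q\cup Q^-$, for suitable compact identity neighborhoods $Q\subset N_i$ and $Q^-\subset N_i^-$. Choose these so that no sequence of unit vectors is almost invariant under $Q\cup Q^-$. Let $\mu,\mu^-$ be the normalized Haar measures on $Q^2$ and $(Q^-)^2$.

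Suppose $\|w_k\|\le1$ and $\|\pi(\mu)w_k\|\to1$. Uniform convexity gives
\[ \int\|\pi(u)w_k-\pi(\mu)w_k\|\,d\mu(u)\to0. \]
For $x\in Q$, average the identity $\|\pi(x)w_k-w_k\|=\|\pi(ux)w_k-\pi(u)w_k\|$ over $u\in Q$. This shows that $w_k$ is almost invariant under $Q$, and hence $\pi(\mu)w_k-w_k\to0$. The same applies to $\mu^-$. Therefore
\begin{equation}\label{eq:q} q_0=\|\pi(\mu^-)\pi(\mu)\|<1. \end{equation}

Let $m=\lfloor\sqrt{|n|}\rfloor$ and $k=\lfloor\delta m\rfloor$ for a small $\delta>0$. Write $a^n=b_0\cdots b_k$, where each $b_l$ is of the form $a^{n'}$ with $n'\in\bbN^r$ and $n'_i\geq m$. We claim that for all $x_1,\dots,x_k\in\supp\mu^-\cdot\supp\mu$ and $l\le k$,
\[ b_0x_1b_1\cdots x_lb_l=y_l\,b_0\cdots b_l\,y_l'\quad\text{with}\quad\|y_l-1\|,\ \|y'_l-1\|\le C_0^{\,l}e^{-cm}. \]
For the inductive step put $b=b_0\cdots b_{l-1}$ and $x_l=u^-u$, and decompose $(u^-)^{-1}y'_{l-1}u^-=q^-q$. Then
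\[ y_{l-1}\,b\,y'_{l-1}\,x_lb_l=y_{l-1}(bu^-q^-b^{-1})\cdot bb_l\cdot(b_l^{-1}qub_l), \]
and \eqref{eq:contract} gives the bounds with a fixed $C_0$. We choose $\delta$ such that $C_0^k\le e^{cm/2}$, so all errors stay small.

Thus $\pi(f)\pi(a^n)w$ differs from $\pi(f)\pi(b_0x_1\cdots x_kb_k)w$ by at most $Ce^{-cm/2}\|w\|_{\Lip}$. The average of the latter vector over independent $x_l$ with law $\mu^-*\mu$ has norm at most $Cq_0^k\|w\|$.
\end{proof}

\subsection{Chains and cochains}\label{subsec:chains}
For a set $Z$, let $C_k(Z)$ be the free abelian group on $Z^{k+1}$, with the usual boundary. Cycles of degree $0$ have augmentation zero, and chain maps preserve the augmentation. The \emph{mass} $\|z\|$ of a chain is its $\ell^1$-norm. The \emph{scale} of a chain in $G$ is the largest diameter of its tuples. The \emph{displacement} of a linear map $T$ at $\sigma=(g_0,\dots,g_k)$ is the largest distance from $g_0$ to a vertex of $T\sigma$. We call $T$ \emph{Borel} if, on each piece of a countable Borel partition, $T\sigma$ is a fixed combination of tuples depending on $\sigma$ in a Borel way.

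Let $T,T'$ be chain maps into $C_*(G)$, or into $C_*(\Gamma)$, defined in degrees $\le j$. The recursion
\begin{equation}\label{eq:homotopy}
\Xi\sigma=g_0*(T\sigma-T'\sigma-\Xi\partial\sigma),
\end{equation}
where $g_0*$ prepends $g_0$, gives $T-T'=\partial\Xi+\Xi\partial$ in these degrees. The homotopy $\Xi$ is equivariant or Borel if $T$ and $T'$ are. Its mass and displacement at $\sigma$ are bounded linearly by $\diam\sigma$ and by those of $T,T'$ at the faces of $\sigma$. Two maps $f_0,f_1$ of sets are also homotopic through the \emph{prism}
\[ (g_0,\dots,g_k)\mapsto\sum_i(-1)^i(f_0g_0,\dots,f_0g_i,f_1g_i,\dots,f_1g_k). \]

\begin{lemma}\label{lem:fillG}
A cycle $z\in C_{k-1}(G)$ of scale $\le D$ with vertices in the ball $B(g,L)$ bounds a chain of scale $\le C(D+1)$ and mass $\le C(L+1)\|z\|$ with vertices in $B(g,C(L+1))$.

There is a $G$-equivariant Borel chain map $\Sd\colon C_*(G)\to C_*(G)$ such that, in each degree, $\Sd\sigma$ has bounded scale and its mass and displacement are polynomially bounded in $\diam\sigma$.
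\end{lemma}

\begin{proof}
Let $g=1$. Projections onto concentric balls in a CAT(0) space are $1$-Lipschitz. They give Borel maps $p_t\colon G\to G$, $t\in\bbN$, with $p_0\equiv1$, with $p_tx=x$ for $t\geq C(1+|x|)$, and with
\[ |p_tx|\le C(1+|x|),\qquad d(p_tx,p_{t+1}x')\le C(1+d(x,x')). \]
Add the prisms between consecutive $p_t$ and the cone $1*p_0z$. For the second statement, let $\Sd$ be the identity in degree $0$. Define $\Sd(1,g_1,\dots,g_k)$ as the above filling of $\Sd\partial(1,g_1,\dots,g_k)$, and extend equivariantly.
\end{proof}

A \emph{cochain} is an equivariant, locally bounded Borel map $\omega\colon G^{k+1}\to W$ with separable range. Fix a test function $\phi\geq0$ of integral one and put
\[ M\omega(g_0,\dots,g_k)=\int\omega(g_0u_0,\dots,g_ku_k)\prod_i\phi(u_i)\,du_i. \]
Then $M$ is a cochain map with values in continuous cochains. An averaged prism is a homotopy from $M$ to the identity, and it preserves continuity. So our cochains compute $H^*(G,W)$. By equivariance,
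\begin{equation}\label{eq:M}
M\omega(\sigma)=\int_{G^k}\pi(f_{\sigma,y})\,\omega(1,y)\,dy,\qquad f_{\sigma,y}(x)=\phi(g_0^{-1}x)\prod_{i\geq1}\phi(g_i^{-1}xy_i).
\end{equation}
For bounded $\sigma$, only bounded $y$ contribute and the $f_{\sigma,y}$ form a bounded family. In particular, $\|M\omega(\sigma)\|_{\Lip}$ is locally bounded.

\subsection{Pushing chains towards the Tits building}\label{subsec:push}
Write $G=G''\times G'$, where $G'$ is a product of factors, of rank $r'\geq1$. Let $\Delta$ be the Tits building of $G'$, which has dimension $r'-1$. Its simplices are the cosets $gP_I$ with $I\subset\{1,\dots,r'\}$. We orient them by type and denote the simplicial chain complex by $C_*(\Delta)$.

Let $\fd$ be a chamber and $\xi$ a possibly empty simplex of dimension $\le r'-2$. Their convex hull is the intersection of the half-apartments containing both, taken in any apartment containing both \cite{AB}. There is such a half-apartment because $\xi$ lies in a wall. So the hull is contractible. It is fixed pointwise by the common stabilizer of $\fd$ and $\xi$. By induction on the dimension we obtain chains $\cn_\fd\xi$ in the hull such that
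\[ \partial\cn_\fd\xi=\xi-\cn_\fd\partial\xi,\qquad g\cn_\fd\xi=\cn_{g\fd}g\xi. \]
It suffices to choose them for the standard chamber and the simplices of the standard apartment. They have bounded mass and depend on $(\fd,\xi)$ in a Borel way.

Let $\calV$ be the set of pairs $v=(\xi,n)$, where $n\in\bbN^{r'}$ and $\xi$ is a simplex of type $\supp n$. Let $0\in\calV$ be the pair with $n=0$. A simplex of type $I$ and its faces span an orthant $\bbN^I\subset\calV$. For $g\in G$ put
\[ e(g,v)=gka^n,\qquad\text{where } k\in K\cap G' \text{ and } g^{-1}\xi=kP_{\supp n}. \]
We take $k$ to be a Borel function of $g^{-1}\xi$, with $k=1$ for $v=0$. Then $e$ is $G$-equivariant and $e(g,0)=g$. By \eqref{eq:contract},
\begin{equation}\label{eq:e}
d\bigl(e(g,(\xi,n)),gua^n\bigr)\text{ is bounded in terms of }|u|\text{ whenever }\xi=guP_{\supp n}.
\end{equation}
Hence $d(e(g,v),e(g',v'))$ is bounded in terms of $d(g,g')$ if $v$ and $v'$ lie in one unit cube of an orthant.

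\begin{lemma}\label{lem:push}
Let $\Omega$ be a chain map into $C_*(\Delta)$ of bounded mass, defined on the tuples in $G$ of dimension $<r'$ and diameter $\le D$. Let $R\colon G\to\bbN$. There is a map $\Theta_R$ of degree one on these tuples, equivariant or Borel if $\Omega$ and $R$ are, such that $\psi_R=\id+\partial\Theta_R+\Theta_R\partial$ has the following property.

If $\sigma=(g_0,\dots,g_k)$ and $R_-\le R(g_i)\le R_+$ for all $i$, then $\psi_R\sigma$ has scale $\le C$ and mass $\le C(1+R_+)^r$. Its vertices have the form $e(g_i,(\xi,n))$, where $R_-\le|n|\le R_+$ and $\xi$ is a face of a simplex occurring in $\Omega\tau$ for a face $\tau$ of $\sigma$.

For constant $R$, the chain $(\Theta_{R+1}-\Theta_R)\sigma$ has the same property with $R_-=R$ and $R_+=R+1$, and $\Theta_0=0$.
\end{lemma}

\begin{proof}
Let $\times$ be the Eilenberg--Zilber shuffle product and $\ell_R=\sum_{n<R}(n,n+1)\in C_1(\bbN)$. For a $k$-simplex $\xi$ of $\Delta$, let $Q_R\xi\in C_{k+1}(\calV)$ be the cube $\ell_R\times\dots\times\ell_R$ in the orthant of $\xi$. Put $Q_R\emptyset=(0)$. The Leibniz rule gives
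\[ \partial Q_R\xi=Q_R^+\xi-Q_R\partial\xi, \]
where all vertices of $Q^+_R\xi$ have $|n|=R$. For $R'\le R$, all vertices of $Q_R\xi-Q_{R'}\xi$ have $R'\le|n|\le R$. Each tuple in these chains lies in a unit cube.

Put $J\tau=Q_{R(g_0)}\Omega\tau$ for $\tau=(g_0,\dots,g_k)$. Let $\varepsilon$ be the chain map that sends every vertex to $(0)$ and vanishes in positive degrees. Then
\[ (\varepsilon+\partial J+J\partial)\tau=Q^+_{R(g_0)}\Omega\tau+(Q_{R(g_1)}-Q_{R(g_0)})\Omega(g_1,\dots,g_k), \]
with the last term absent for $k=0$. Define
\[ \Theta_R\sigma=\sum_{p=0}^k(-1)^p\,e_*\bigl((g_0,\dots,g_p)\times J(g_p,\dots,g_k)\bigr). \]
The Alexander--Whitney diagonal and the shuffle product are chain maps, and $e(g,0)=g$. Therefore
\[ \psi_R\sigma=\sum_{p=0}^k e_*\bigl((g_0,\dots,g_p)\times(\varepsilon+\partial J+J\partial)(g_p,\dots,g_k)\bigr). \]
All claims follow from these formulas and \eqref{eq:e}.
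\end{proof}

\subsection{Vanishing below the rank}

\begin{theorem}\label{thm:G}
Let $W$ be a super-reflexive module of $G=G''\times G'$ on which every factor of $G'$ has a spectral gap. Then $H^j(G,W)=0$ for $j<r'$. If $W^{G''}=0$, then also $H^{r'}(G,W)=0$.
\end{theorem}

\begin{proof}
Let $\fc_0$ be the standard chamber. The recursion $\Omega\sigma=\cn_{g_0\fc_0}\Omega\partial\sigma$ defines a $G$-equivariant Borel chain map of bounded mass on all tuples of dimension $<r'$. We apply Lemma~\ref{lem:push} with constant $R$; its formulas do not depend on $D$. In degree $r'$ we put $\psi_R=\id+\Theta_R\partial$, so that $\psi_R$ is still a chain map.

Let $\omega$ be a cocycle of degree $j\le r'$. Replacing it by $M\omega$, we may assume that $\|\omega(\cdot)\|_{\Lip}$ is locally bounded. We have
\begin{equation}\label{eq:primitive} \omega\psi_R=\omega+d(\omega\Theta_R). \end{equation}
Let $\sigma$ range over a bounded set of tuples and $f$ over a bounded family of test functions on $G'$. Call a sequence of $j$-chains $z_R$ \emph{remote} if $\|z_R\|\le C(1+R)^r$ and each of its tuples is $x\tau$, with $x\in G'$, $|x|\geq cR-C$ and $\tau$ in a fixed bounded set. Lemma~\ref{lem:decay}, applied to $G'$, then gives the summable bound
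\[ \|\pi(f)\omega(z_R)\|\le C(1+R)^re^{-c\sqrt R}. \]

The sequence $(\Theta_{R+1}-\Theta_R)\sigma$ is remote. Hence $\pi(f)\omega(\Theta_R\sigma)$ converges uniformly. By \eqref{eq:M} and Fubini's theorem over $G''$, the cochains $M(\omega\Theta_R)$ converge locally uniformly to a cochain $\beta$. By \eqref{eq:primitive}, $\pi(f)\omega(\psi_R\sigma)$ converges uniformly as well. If its limit is always zero, then $M(\omega\psi_R)\to0$ and $M\omega=-d\beta$, as required.

For $j<r'$ the limit is zero because $\psi_R\sigma$ is remote. Let $j=r'$ and $y\in G''$. Let $\mathrm{Pr}$ be the prism between the identity and left translation by $y$. As $\omega$ is a cocycle,
\[ \pi(y)\omega(\psi_R\sigma)-\omega(\psi_R\sigma)=\omega(\mathrm{Pr}\,\psi_R\partial\sigma). \]
Since $y$ commutes with $G'$, the sequence $\mathrm{Pr}\,\psi_R\partial\sigma$ is remote. So the limit of $\pi(f)\omega(\psi_R\sigma)$ lies in $W^{G''}=0$.
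\end{proof}

\section{Lattices in semisimple groups}\label{sec:lattices}

Let $\Gamma<G$ be a lattice and $Y=\Gamma\bs G$, with its invariant probability measure. Let $\rho$ be the representation on $L^2(Y)$ by right translation. In this section we assume $r\geq2$ and
\begin{equation}\tag{SG}\label{eq:SG}
\text{every factor of $G$ has a spectral gap on } L^2_0(Y).
\end{equation}
We use \S\ref{subsec:push} with $G'=G$. The \emph{height} of $g\in G$ is $h(g)=d(g,\Gamma)$. The height of a chain is the largest height of its vertices. We fix a $\Gamma$-equivariant Borel map $\pr\colon G\to\Gamma$ with $d(g,\pr g)=h(g)$ that is the identity on $\Gamma$.

\subsection{Generic chambers avoid the cusps}
By \eqref{eq:q} there is a compactly supported probability measure $\mu$ such that $\rho(\mu)$ has norm $q_0<1$ on $L^2_0(Y)$. The indicator functions of $\{h\le1\}$ and $\{h>1+Cn\}$ pair to zero under $\rho(\mu)^n$. So the product of their volumes is at most $q_0^n$, and
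\begin{equation}\label{eq:cusp} \vol\{h>t\}\le Ce^{-ct}. \end{equation}

Let $\nu$ be the probability measure on the set $G/P$ of chambers that is invariant under a transitive compact subgroup. It is the image of the normalized Haar measure on a compact set $U\subset G$ of positive measure. Put $\nu_g=g_*\nu$. Then $\nu_{g'}\le C_D\nu_g$ for $d(g,g')\le D$. We call a $\Gamma$-equivariant family $(\calB_g)_{g\in G}$ of sets of chambers \emph{thin} if, for every $D$, the outer $\nu_g$-measure of
\[ \calB_g^D=\bigcup_{d(g,g')\le D}\calB_{g'} \]
tends to zero as $h(g)\to\infty$.

\begin{lemma}\label{lem:thin}
Let $\calB_g$ be the set of chambers having a face $\xi$ such that $h(e(g,(\xi,n)))>\sqrt{h(g)}$ for some $n$ with $h(g)^3/2\le|n|\le2h(g)^3$. This family is thin.
\end{lemma}

\begin{proof}
Let $t=h(g)$ be large. We may assume $|g|=t$. If $u\in U$ and $guP\in\calB_g^D$, then \eqref{eq:e} gives $h(gua^n)>\sqrt t/2$ for some $n$ with $t^3/3\le|n|\le3t^3$. There are $O(t^{3r})$ such $n$. Fix one of them.

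Smoothing an indicator function and using \eqref{eq:cusp}, we find $\chi\geq0$ on $Y$ that equals $1$ on $\{h>\sqrt t/2\}$ and satisfies $\int\chi\le Ce^{-c\sqrt t}$ and $\|\chi\|_{\Lip}\le C$. Choose test functions $f,f'\geq0$ with $f*f'\geq1_U$. The measure of the set of $u$ in question is at most $(\rho(f)\rho(f')\rho(a^n)\chi)(g)$.

The map $g\cdot\supp f\to Y$ is at most $Ce^{Ct}$-to-one. So $|\rho(f)F(g)|\le Ce^{Ct}\|F\|$ for $F\in L^2(Y)$. By Lemma~\ref{lem:decay}, applied to $\chi-\int\chi$, the measure is at most
\[ Ce^{-c\sqrt t}+Ce^{Ct-ct^{3/2}}. \]
This is $o(t^{-3r})$.
\end{proof}

\begin{lemma}\label{lem:lower}
For every sufficiently large $D$ there are $T\geq2$, $b>0$ and a $\Gamma$-equivariant chain map $\varphi$ from the complex of chains in $G$ of degree $<r$ and scale $\le D$ to itself, with the following property. If a tuple $\sigma$ has height $t$, then $\varphi\sigma$ has height $\le\max(T,t^{2/3})$, and its mass and displacement are at most $\max(T,t)^b$.
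\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$ and a thin family $\calB$. Call a chamber $\fd$ \emph{admissible for $(g,\fc)$} if it is opposite to $\fc$ and the apartment spanned by $\fc$ and $\fd$ has no chamber in $\calB^D_g$. Let $\calB'_g$ be the set of $\fc$ for which the non-admissible $\fd$ have outer $\nu_g$-measure $\geq\eta$. Note that $\calB_g\subset\calB_g'$.

We claim that $\calB'$ is thin. Opposite pairs form a conull $G$-orbit in $G/P\times G/P$. Each chamber of the apartment spanned by such a pair is a $G$-equivariant function of the pair, so its law under $\nu\otimes\nu$ is absolutely continuous. Hence, for every $D_1$, the pairs whose apartment meets $\calB_g^{D+D_1}$ have outer $\nu_g\otimes\nu_g$-measure tending to zero as $h(g)\to\infty$. If $\fc\in\calB'_{g'}$ with $d(g,g')\le D_1$, then the slice of this set over $\fc$ has outer $\nu_g$-measure $\geq\eta/C_{D_1}$. Markov's inequality proves the claim.

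Let $\calB^{(r-1)}$ be the family of Lemma~\ref{lem:thin}, and put $\calB^{(k-1)}=(\calB^{(k)})'$. For each tuple $\sigma=(g_0,\dots,g_k)$ with $k<r$ and diameter $\le D$ we now define a chain $\Omega\sigma$ and a set $\calF(\sigma)$ of chambers whose faces support it. We do so by induction on $k$, on representatives of the free $\Gamma$-orbits. Choose a chamber $\fd$ and put $\Omega\sigma=\cn_\fd\Omega\partial\sigma$. For $k=0$ let $\calF(\sigma)=\{\fd\}$. For $k>0$, choose an apartment containing $\fc$ and $\fd$ for each $\fc\in\calF(\tau)$ and each facet $\tau$ of $\sigma$. Let $\calF(\sigma)$ consist of the chambers of these apartments. Then $|\calF(\sigma)|\le N$ for a constant $N$ depending only on $G$. We take $\eta<(rNC_D)^{-1}$.

If all vertices of $\sigma$ are high enough, we can arrange that
\[ \calF(\sigma)\cap\calB^{(k)}_{g_i}=\emptyset\quad\text{for all } i. \]
For $k=0$ this follows from thinness. For $k>0$, each $\fc\in\calF(\tau)$ lies outside $(\calB^{(k)})'_g$, where $g$ is the first vertex of the facet $\tau$. So the chambers that are not admissible for $(g,\fc)$ with respect to $\calB^{(k)}$ have outer $\nu_{g_0}$-measure $<C_D\eta$. There are at most $rN$ such pairs $(g,\fc)$. Hence some $\fd$ is admissible for all of them, and we choose it.

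Apply Lemma~\ref{lem:push} to $\Omega$ and $R(g)=\lceil h(g)^3\rceil$. If $\sigma$ has large height $t$, then $\calF(\sigma)$ avoids every $\calB_{g_i}^{(r-1)}$, so $\psi_R\sigma$ has height $\le\sqrt t$. Tuples of bounded height are mapped to chains of bounded height. Mass and displacement are polynomial in $t$. So $\varphi=\Sd\circ\psi_R$ has the required properties, provided $D$ exceeds the scale of $\Sd$.
\end{proof}

\subsection{Polynomial fillings below the rank}

\begin{prop}\label{prop:fill}
Let $1\le k<r$. For every $D_1$ there is $C$ such that every cycle $z\in C_{k-1}(\Gamma)$ of scale $\le D_1$ with vertices in $B(\gamma,L)$, $\gamma\in\Gamma$, bounds a chain in $C_k(\Gamma)$ of scale $\le C$ and mass $\le C(L+1)^C\|z\|$, with vertices in $B(\gamma,C(L+1)^C)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:fillG}, $z=\partial w$ for a chain $w$ in $G$ of scale $\le D$, height $\le L'$ and mass $\le L'\|z\|$. Here $L'=C(L+3)$, and $D$ depends only on $D_1$. Let $\varphi$ be as in Lemma~\ref{lem:lower}. After $n=O(1+\log\log L')$ iterations, $\varphi^nw$ has height $\le T$. Its mass is at most
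\[ \|w\|\prod_{i<n}\max\bigl(T,(L')^{(2/3)^i}\bigr)^b\le T^{bn}(L')^{3b}\|w\|. \]
The chains $\varphi^iz$ have height $\le T$ and mass $\le T^{bi}\|z\|$. On tuples of height $\le T$, the homotopy $\Xi$ between $\varphi$ and $\id$ from \eqref{eq:homotopy} has bounded mass and displacement. Now
\[ z=\partial\Bigl(\varphi^nw-\sum_{i<n}\Xi\varphi^iz\Bigr). \]
This filling has bounded scale and bounded height. Its mass divided by $\|z\|$, and the distance of its vertices from $\gamma$, are polynomially bounded in $L$. Apply $\pr$.
\end{proof}

\subsection{Induction}\label{subsec:induction}
Let $V$ be a super-reflexive $\Gamma$-module. We write $W=L^2(Y,V)$ for the space of measurable $\Phi\colon G\to V$ with $\Phi(\gamma x)=\gamma\Phi(x)$ and $\int_Y\|\Phi\|^2<\infty$. It is a super-reflexive $G$-module under right translation $\pi$.

A closed submodule $W_0\subset W$ is \emph{evaluable} if the map $\Phi\mapsto\Phi(1)$ on its continuous elements extends to an isomorphism $\ev$ of $W_0$ onto a closed subspace $V_0\subset V$. Then $\ev$ is $\Gamma$-equivariant and extends the $\Gamma$-action on $V_0$ to $G$. Moreover, $\Phi(x)=\ev(\pi(x)\Phi)$ almost everywhere, for every $\Phi\in W_0$.

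\begin{prop}\label{prop:induction}
Suppose $W=W_0\oplus W_1$, where $W_0$ is evaluable and all closed submodules of $W_1$ have vanishing cohomology in degrees $<r$. Then $H^j(G,V_0)\cong H^j(\Gamma,V_0)\cong H^j(\Gamma,V)$ for $j<r$, via the natural maps.
\end{prop}

\begin{proof}
Let $H^*_\pol$ be the cohomology of the complex of $\Gamma$-equivariant Borel maps $G^{k+1}\to V$ with separable range that are polynomially bounded in $\diam\sigma+h(g_0)$. Let $j<r$.

We first show that restriction $H^j_\pol\to H^j(\Gamma,V)$ is bijective. By Proposition~\ref{prop:fill} and induction on the degree, there is an equivariant chain map $C_k(\Gamma)\to C_k(\Gamma)$, $k<r$, whose values have bounded scale and whose mass and displacement are polynomial in the diameter. Let $\vartheta\colon C_k(G)\to C_k(\Gamma)$ be its composition with $\pr$. Tuples of bounded diameter in $\Gamma$ form finitely many orbits. So $\omega\vartheta$ is polynomially bounded for every cochain $\omega$ of $\Gamma$ of degree $<r$.

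If $\omega$ is a $j$-cocycle, then so is $\omega\vartheta$, since $\vartheta$ maps boundaries to cycles and these bound in $C_*(\Gamma)$. Its restriction is cohomologous to $\omega$ by \eqref{eq:homotopy}. This proves surjectivity. If a polynomial cocycle $\omega$ restricts to $d\beta$, then $\omega\vartheta=d(\beta\vartheta)$. By \eqref{eq:homotopy}, $\omega-\omega\vartheta$ has a polynomial primitive too. This proves injectivity.

Next consider
\[ H^j(G,W_0)\xrightarrow{\ \alpha\ }H^j_\pol\xrightarrow{\ \iota\ }H^j(G,W), \]
where $\alpha\omega=\ev\circ\,\omega\circ\Sd$ and $(\iota\omega)(\sigma)(x)=\omega(x\sigma)$. The map $\iota$ is well defined by \eqref{eq:cusp}. The composition is induced by $W_0\subset W$, so it is bijective.

The map $\iota$ is injective. Indeed, let $\iota\omega=d\beta$. By \eqref{eq:M} the values of $M\beta$ are continuous functions. So $\sigma\mapsto M\beta(\sigma)(1)$ is a $\Gamma$-equivariant primitive of $M\omega$. Thus $\omega$ restricts to zero in $H^j(\Gamma,V)$, and it vanishes in $H^j_\pol$ by the first step.

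It follows that $\alpha$ is bijective, and hence so is $H^j(G,V_0)\to H^j(\Gamma,V)$. The same argument applies to $V_0$ in place of $V$, because $L^2(Y,V_0)=W_0\oplus(W_1\cap L^2(Y,V_0))$.
\end{proof}

\section{The spectral gap conjecture}\label{sec:gap}

In this section the characteristic is zero, $\Gamma$ is irreducible, $V$ is unitary and $W=L^2(Y,V)$. We do not assume \eqref{eq:SG} unless we say so.

For each $s$ fix a symmetric, compactly supported probability measure $\mu_s$ on $G_s$. We take it to be the convolution square of a symmetric continuous density that is positive on a generating identity neighborhood. Then $T_s=\pi(\mu_s)$ is positive, and $G_s$ has a spectral gap on a unitary representation if and only if $\|T_s\|<1$ there. For $0<\theta<1$ let $\Pi_s^\theta$ be the spectral projection of $T_s$ for $[\theta,1]$. It commutes with the other factors.

\subsection{Three estimates}
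If $G_s$ has a spectral gap on a unitary representation $\tau$, then a dense set of vectors has matrix coefficients in $L^p(G_s)$ for some $p<\infty$; see Gorfine \cite{Gor}. So some power $\tau^{\otimes N}$ is weakly contained in the regular representation $\lambda$ \cite{CHH}. The next lemma is a form of Nevo's transfer principle \cite{Nevo}.

\begin{lemma}\label{lem:transfer}
Let $\tau$ and $N$ be as above. Let $\sigma$ be a continuous representation of $G_s$ on a Hilbert space with $\sup_g\|\sigma(g)\|\le A$. Then $\|(\sigma\otimes\tau)(\mu)\|\le A^2\|\lambda(\mu)\|^{1/2N}$ for every probability measure $\mu$.
\end{lemma}

\begin{proof}
Put $\sigma'=(\sigma\otimes\bar\sigma)^{\otimes N}$ and $\tau'=(\tau\otimes\bar\tau)^{\otimes N}$. Jensen's inequality for the $2N$-th power of a matrix coefficient gives $\|(\sigma\otimes\tau)(\mu)\|^{2N}\le\|(\sigma'\otimes\tau')(\mu)\|$. Since $\tau'$ is weakly contained in $\lambda$, this is at most $\|(\sigma'\otimes\lambda)(\mu)\|$. Multiplication by $\sigma'(g)^{-1}$ conjugates $\sigma'\otimes\lambda$ to a multiple of $\lambda$, with distortion at most $A^{4N}$.
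\end{proof}

\begin{lemma}\label{lem:spread}
Suppose $\rho(\mu_s)$ has norm $\le\kappa<1$ on $L^2_0(Y)$. Then for all $\Phi\in\Pi_s^\theta W$, all measurable $B\subset Y$ and all $N\in\bbN$,
\begin{equation}\label{eq:spread}
\|1_B\Phi\|\le C\theta^{-N}\bigl(\vol(B)^{1/2}+\kappa^N\bigr)\|\Phi\|,
\end{equation}
with $C=1$.
\end{lemma}

\begin{proof}
Write $\Phi=T_s^N\Phi_N$ with $\|\Phi_N\|\le\theta^{-N}\|\Phi\|$, and put $F(x)=\|\Phi_N(x)\|$. Pointwise, $\|\Phi(x)\|\le\rho(\mu_s)^NF(x)$. The right side is the sum of the constant $\int F\le\|\Phi_N\|$ and a function of norm at most $\kappa^N\|\Phi_N\|$.
\end{proof}

We call a function on $Y$ \emph{regular} if it is the sum of a constant and the $\Gamma$-periodization of a test function.

\begin{lemma}\label{lem:diagonal}
For every $0<\kappa<1$ there is an integer $L$, depending only on $\kappa$, $G$ and the measures $\mu_s$, with the following property. Let $E\subset W$ be a closed $G_{s'}$-invariant subspace whose elements satisfy \eqref{eq:spread} for some $C$ and $\theta$. Let $\Phi\in E$ and let $\varphi$ be regular. Then there is $C'$ such that for all $n$,
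\[ \|T_{s'}^n(\varphi\Phi)\|\le C'\theta^{-Ln}(I_n+\kappa^n),\qquad I_n=\bigl\|(\rho\otimes\pi)(\mu_{s'})^n(\varphi\otimes\Phi)\bigr\|. \]
\end{lemma}

\begin{proof}
Write $\mu^n$ for the $n$-th convolution power of $\mu_{s'}$. It is supported in $\{|g|\le An\}$ for some $A$. For such $g$ we have
\[ |\varphi(xug)-\varphi(xg)|\le Ce^{2An}\|u-1\|, \]
and $x\mapsto\varphi(xg)$ is one fixed constant on $\{h>An+C\}$. Cover $\{|x|\le An+C\}$ by translates of $\{\|u-1\|\le\kappa^ne^{-2An}\}$. By a volume count we obtain a partition of $Y$ into $m\le Ce^{A'n}$ sets $B_l$, on each of which all functions $\varphi(\cdot\,g)$ with $|g|\le An$ oscillate by at most $C\kappa^n$. Here $A'$ depends only on $G$, $A$ and $\kappa$. We discard the null sets among the $B_l$.

For $y\in Y$ put
\[ \Psi_y=\int\varphi(yg)\,\pi(g)\Phi\,d\mu^n(g)\in E. \]
Then $\|\Psi_y\|\le C$ and $\int_Y\|\Psi_y\|^2\,dy=I_n^2$. Choose $y_l\in B_l$ with $\sum_l\vol(B_l)\|\Psi_{y_l}\|^2\le I_n^2$. We have $T_{s'}^n(\varphi\Phi)(x)=\int\varphi(xg)\Phi(xg)\,d\mu^n(g)$. For $x\in B_l$ this differs from $\Psi_{y_l}(x)$ by at most $C\kappa^n\int\|\Phi(xg)\|\,d\mu^n(g)$. Together with \eqref{eq:spread} we obtain
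\begin{align*}
\|T_{s'}^n(\varphi\Phi)\|&\le C\kappa^n+\Bigl(\sum_l\|1_{B_l}\Psi_{y_l}\|^2\Bigr)^{1/2}\\
&\le C\kappa^n+C\theta^{-N}\bigl(I_n+m^{1/2}\kappa^N\bigr).
\end{align*}
Take $N=Ln$, where $e^{A'/2}\kappa^L\le\kappa$.
\end{proof}

\subsection{Vectors that are almost invariant under two factors}
Let $Z_s$ be the projection onto the closed span of $\pi(G_s)\Pi_s^\theta W$. It lies in the center of the von Neumann algebra generated by $\pi(G_s)$. So the $Z_s$ commute with $G$ and with each other, and they preserve all closed submodules. On $\ker Z_s$ we have $\|T_s\|\le\theta$.

\begin{prop}\label{prop:constant}
Assume \eqref{eq:SG}. There is $\theta<1$, independent of $V$, such that for $s\neq s'$, $\Phi\in Z_sW$ and $\Psi\in Z_{s'}W$, the function $x\mapsto\langle\Phi(x),\Psi(x)\rangle$ is almost everywhere constant.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:transfer} and non-amenability there is $\kappa<1$ that bounds the norm of every $\mu_s$ on $L^2_0(Y)\otimes\mathcal H$, for every unitary representation $\mathcal H$. Take $L$ from Lemma~\ref{lem:diagonal} and choose $\theta<1$ with $\theta^{L+1}>\kappa$.

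First let $\Phi\in\Pi_s^\theta W$ and $\Psi\in\Pi_{s'}^\theta W$. The space $E=\Pi_s^\theta W$ is $G_{s'}$-invariant and satisfies \eqref{eq:spread}. If $\varphi$ is regular of mean zero, then $I_n\le C\kappa^n$. Write $\Psi=T_{s'}^n\Psi_n$ with $\|\Psi_n\|\le\theta^{-n}\|\Psi\|$. Then
\[ |\langle\varphi\Phi,\Psi\rangle|=|\langle T_{s'}^n(\varphi\Phi),\Psi_n\rangle|\le C\bigl(\kappa\,\theta^{-L-1}\bigr)^n\longrightarrow0. \]
So the integrable function $\langle\Phi(x),\Psi(x)\rangle$ annihilates all regular functions of mean zero. Hence it is constant.

For $g\in G_s$ and $g'\in G_{s'}$ we have
\[ \langle\pi(g)\Phi(x),\pi(g')\Psi(x)\rangle=\langle\pi(g')^{-1}\Phi(xgg'),\pi(g)^{-1}\Psi(xgg')\rangle. \]
This is constant too, since $\pi(g')^{-1}\Phi\in\Pi^\theta_sW$ and $\pi(g)^{-1}\Psi\in\Pi_{s'}^\theta W$. The claim follows by linearity and $L^1$-continuity.
\end{proof}

\begin{prop}\label{prop:uniform}
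Let $r\geq2$. For every $s$ there is $\theta'<1$ such that $\|T_s\|\le\theta'$ on $L^2_0(\Gamma'\bs G)$ for all subgroups $\Gamma'<\Gamma$ of finite index. In particular, \eqref{eq:SG} holds.
\end{prop}

\begin{proof}
If $G$ is simple, this follows from property~T. Otherwise, Margulis' arithmeticity theorem \cite[Chapter~IX]{Mar} shows that $\Gamma$ is commensurable to a congruence lattice $\Gamma_0$ in a simply connected, absolutely almost simple group $\mathbf H$ over a number field $k$. By Clozel's theorem \cite{Clo}, every non-compact $\mathbf H(k_v)$ has a spectral gap on $L^2_0(\mathbf H(k)\bs\mathbf H(\mathbb A_k))$. So $\Gamma_0$ satisfies \eqref{eq:SG}. It suffices to treat subgroups $\Gamma'<\Gamma_0$ of finite index. Let $\kappa,L,\theta$ be as in the previous proof, for $\Gamma_0$.

We have $W=L^2(\Gamma'\bs G)=L^2(\Gamma_0\bs G,V)$ with $V$ finite dimensional. Fix $s'\neq s$. By Proposition~\ref{prop:constant}, evaluation at $1$ is an isometry from the continuous elements of $Z_sZ_{s'}W$ into $V$. So this module is finite dimensional, and hence consists of constants. Therefore $\|T_{s'}\|\le\theta$ on $W'=Z_sW\ominus\bbC$. Apply Lemma~\ref{lem:transfer} to the direct sum of the $W'$ over all $\Gamma'$. We obtain $\kappa'<1$, independent of $\Gamma'$, that bounds the norm of $\mu_{s'}$ on $L^2(\Gamma'\bs G)\otimes W'$.

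Choose $\theta'\in(\theta,1)$ with $(\theta')^L>\max(\kappa,\kappa')$, and put $E=\Pi_s^{\theta'}W\ominus\bbC\subset W'$. Apply Lemma~\ref{lem:spread} on $\Gamma_0\bs G$ to the image of a set $B\subset\Gamma'\bs G$. This shows that $E$ satisfies \eqref{eq:spread} on $\Gamma'\bs G$, with $\theta'$ and $C=[\Gamma_0:\Gamma']^{1/2}$. For $\Phi\in E$ and regular $\varphi$ on $\Gamma'\bs G$, Lemma~\ref{lem:diagonal} gives
\[ \Bigl|\int\varphi\Phi\Bigr|=\Bigl|\int T_{s'}^n(\varphi\Phi)\Bigr|\le C(\theta')^{-Ln}\bigl((\kappa')^n+\kappa^n\bigr)\longrightarrow0. \]
Thus $E=0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

By irreducibility every factor acts ergodically on $Y$. So \eqref{eq:SG} holds by property~T if no factor has rank one, and by Proposition~\ref{prop:uniform} in characteristic zero.

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
The chains of bounded scale in $C_*(\Gamma)$ form complexes of finitely generated free $\bbZ\Gamma$-modules. Proposition~\ref{prop:fill} and Brown's criterion \cite{Bro} give $FP_{r-1}$. Take a free resolution that is finitely generated in degrees $<r$. A cycle of positive degree in it splits, additively for the mass, into connected cycles, and the diameter of a connected cycle is bounded linearly by its mass. Transfer each of them to $C_*(\Gamma)$, fill it by Proposition~\ref{prop:fill}, and transfer back. The comparison maps and homotopies have bounded mass on finitely generated submodules, so the filling is polynomial.
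\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
We verify the hypothesis of Proposition~\ref{prop:induction}. Let $E_s$ be the mean ergodic projection of $W$ onto $W^{G_s}$. It maps $\Phi$ to the unique invariant vector in the closed convex hull of $\pi(G_s)\Phi$. These contractions commute with $G$ and with each other, and they preserve closed submodules. For $\Phi\in W^{G_s}$ the function $\|\Phi(x)\|$ is constant, by ergodicity.

\emph{Cases \textup{(a)} and \textup{(b)}.} Put $W_0=\sum_sE_sW$ and $W_1=\bigcap_s\ker E_s$, so that $W=W_0\oplus W_1$. Let $G''$ be the factor of rank one, or the trivial group if there is none. By Theorems~\ref{thm:degone} and~\ref{thm:G}, closed submodules of $W_1$ have no cohomology below degree $r$.

Evaluation is isometric on each $E_sW$. Order $S$. For $\Phi\in W_0$ we have
\begin{equation}\label{eq:sum} \Phi=\sum_s\prod_{s'<s}(1-E_{s'})E_s\Phi. \end{equation}
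So evaluation extends to a bounded $\Gamma$-map $\ev\colon W_0\to V$. Fix $s$. By irreducibility there are $\gamma_n\in\Gamma$ that tend to infinity in $G_s$ and to $1$ in the other factors. Matrix coefficients of $G_s$ on $\ker E_s$ vanish at infinity, by Shalom's version of the Howe--Moore theorem \cite[Theorem~9.1]{BFGM}. Hence $\pi(\gamma_n)\Phi\to E_s\Phi$ weakly, and
\[ \|E_s\Phi\|=\|\ev E_s\Phi\|\le\liminf\|\gamma_n\ev\Phi\|=\|\ev\Phi\|. \]
By \eqref{eq:sum}, $\|\Phi\|\le2^{|S|}\|\ev\Phi\|$. So $W_0$ is evaluable.

\emph{Case \textup{(c)}.} Take $\theta$ from Proposition~\ref{prop:constant}. Note that $E_s\le Z_s$. Put
\[ W_0=\sum_{s\neq s'}Z_sZ_{s'}W+\sum_sE_sW,\qquad W_1=W_0^\perp. \]
If $\Phi$ and $\Psi$ each lie in one of these summands, then $\langle\Phi(x),\Psi(x)\rangle$ is constant. This follows from ergodicity if both lie in the same $E_sW$, and from Proposition~\ref{prop:constant} in all other cases. Thus $W_0$ is evaluable, and $\ev$ is isometric.

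A closed submodule of $W_1$ splits along the projections $Z_s$ into finitely many pieces, on each of which at most one $Z_s$ is non-zero. On such a piece all factors but at most one have a spectral gap, and the remaining factor has no invariant vectors. If it has rank at least two, it has a spectral gap as well. Otherwise we take it as $G''$. In both cases Theorem~\ref{thm:G} gives vanishing below degree $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We may assume $r\geq2$. In case (a) above, $W_0=W^G$ and $V_0=V^\Gamma$. So $H^j(\Gamma,V)\cong H^j(G,V^\Gamma)$ for $j<r$, with $G$ acting trivially on $V^\Gamma$. Over a non-archimedean field the right side vanishes for $j>0$, because $G$ acts on its contractible building with compact open stabilizers and with a simplex as quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
If no non-zero subrepresentation of $V$ extends to $G$, then Theorem~\ref{thm:semisimple}(c) gives $H^0(\Gamma,V)=H^1(\Gamma,V)=0$. So $V$ has a spectral gap, which proves (1). The first claim of (2) is Proposition~\ref{prop:uniform}. It implies property~$\tau$, since almost invariant vectors in $\bigoplus\ell^2_0(\Gamma/\Gamma')$ would induce almost invariant vectors in $\bigoplus L^2_0(\Gamma'\bs G)$.
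\end{proof}

\section{Counterexamples}\label{sec:counter}

Let $G=G_1\times G_2=\SL_2(\bbQ_p)\times\SL_2(\bbQ_\ell)$. A definite quaternion algebra split at $p$ and $\ell$ yields a cocompact irreducible lattice $\Gamma$. After passing to a subgroup of finite index, $\Gamma$ is torsion-free and has a non-trivial character $\chi$ of finite order. It acts freely, with finitely many orbits, on the product $X$ of the vertex sets of the two trees.

\subsection{A module in which every submodule is close to the trivial one}
Consider a $(q+1)$-regular tree with root $o$. For $|z|<1$ define a map on finitely supported functions by
\[ j_z\delta_x=z^{d(x,o)}\delta_o+\sqrt{1-z^2}\sum_{o\neq y\in[o,x]}z^{d(x,y)}\delta_y. \]
The bilinear pairing of $j_z\delta_x$ and $j_z\delta_y$ is $z^{d(x,y)}$. By Pytlik--Szwarc and Valette \cite{PS,Val}, automorphisms of the tree act on the norm $\|j_zu\|_{\ell^2}$ with a bound that depends only on an upper bound for $|1-z^2|/(1-|z|)$. This ratio is bounded on the interior $\mathcal U$ of the convex hull of $\{|z|\le9/10\}\cup\{1\}$.

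Let $\mathsf B$ be the completion of $\bbC[X]$ for the norm given by
\[ \|u\|^2=\int_{\mathcal U^2}\|(j_{z_1}\otimes j_{z_2})u\|_{\ell^2}^2\,dz, \]
where $dz$ is Lebesgue measure. This is a Hilbert space of holomorphic functions $\mathcal U^2\to\ell^2(X)$, with bounded point evaluations, on which $\Gamma$ acts uniformly boundedly. We have $j_0=\id$, and $j_z$ is bounded on $\ell^2$ for small $z$. So evaluation at $0$ is injective, and we regard $\mathsf B$ as a subspace of $\ell^2(X)$.

Let $A_1,A_2$ be the simple random walk operators of the two trees, and put $\lambda_q(z)=(qz+z^{-1})/(q+1)$.

\begin{lemma}\label{lem:eigen}
Let $E\to\mathsf B$ be a non-zero bounded map of Banach $\Gamma$-modules. Then there are non-zero $\Gamma$-equivariant maps $X\to E^*$ that are eigenfunctions of $A_1$ and $A_2$, with both eigenvalues real and arbitrarily close to $1$.
\end{lemma}

\begin{proof}
The spherical function with eigenvalue $\lambda_q(z)$ is $\phi_z(d)=\mathbf c(z)z^d+\mathbf c(z')(z')^d$, where $z'=1/(qz)$ and $\mathbf c$ is holomorphic away from $z=0$ and $z=z'$ \cite{FTN}. Each value $\phi_z(d)$ is a polynomial in $\lambda_q(z)$. If $z$ lies in the connected set $\mathcal U_q=\{z\in\mathcal U\mid|z|>\frac45q^{-1/2}\}$, then $z'\in\mathcal U$. By the pairing formula, and the maximum principle at the points where $z=z'$, the functionals
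\[ \Phi_z(y)\colon u\mapsto\sum_xu(x)\,\phi_{z_1}(d(x_1,y_1))\,\phi_{z_2}(d(x_2,y_2))\qquad(y\in X) \]
extend to $\mathsf B$ and depend holomorphically on $z\in\mathcal U_p\times\mathcal U_\ell$. The map $\Phi_z$ is equivariant and has the eigenvalues $\lambda_p(z_1)$ and $\lambda_\ell(z_2)$.

The integral of $\Phi_z(y)$ against the Plancherel measure on $\{|z_1|=p^{-1/2},|z_2|=\ell^{-1/2}\}$ is evaluation at $y$ \cite{FTN}. So for $u\ne0$ in the image of $E$, one of the holomorphic functions $z\mapsto\Phi_z(y)(u)$ is non-zero. It does not vanish at some real points arbitrarily close to $(1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Choose $\zeta\colon X\to\bbC$ of modulus one with $\zeta(\gamma x)=\chi(\gamma)\zeta(x)$. Put
\[ V=\{u\in\mathsf B\mid\zeta u\in\mathsf B\}, \]
with the graph norm. This is a Hilbert space containing $\bbC[X]$, on which $\Gamma$ acts uniformly boundedly. With an equivalent invariant norm it is a super-reflexive module. The maps $u\mapsto u$ and $u\mapsto\zeta u$ are injective $\Gamma$-maps $V\to\mathsf B$ and $V\otimes\bar\chi\to\mathsf B$.

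Apply Lemma~\ref{lem:eigen} to $V$. Normalize the eigenfunctions $\Phi\colon X\to V^*$ to have maximal norm one, attained at a point $y_0$ of a fixed finite set. By uniform convexity, if $\|\Phi(y)\|$ and the eigenvalues tend to $1$, then $\Phi(y')-\Phi(y)\to0$ for all neighbors $y'$ of $y$. By induction on the distance, the vectors $\Phi(y_0)$ are almost invariant. The duality map gives almost invariant vectors in $V$. As $V\subset\ell^2(X)$ has no invariant vectors, $H^1(\Gamma,V)\neq0$.

Suppose that the action on a closed submodule $V_0\ne0$ extends to $G$. The extension is uniformly bounded because $\Gamma$ is cocompact. Apply Lemma~\ref{lem:eigen} to $V_0\otimes\bar\chi$, and restrict each eigenfunction to a $G$-orbit in $X$ on which it is non-zero. We obtain non-zero vectors in
\[ L^2(Y,V_0^*\otimes\chi)\cong V_0^*\otimes L^2(Y,\chi). \]
They are eigenvectors, with eigenvalues tending to $1$, for the probability measure $\mu$ on $G_1$ that corresponds to $A_1^2$. (There is one such measure for each type of vertex, and we pass to a subsequence.) By Proposition~\ref{prop:uniform}, $G_1$ has a spectral gap on $L^2(Y,\chi)\subset L^2_0(\ker\chi\bs G)$. Lemma~\ref{lem:transfer}, applied to the powers of $\mu$, bounds the spectral radius by $\|\lambda(\mu)\|^{1/2N}<1$. This is a contradiction.
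\end{proof}

\subsection{The strong spectral gap conjecture}

\begin{remark}\label{rem:SSG}
This conjecture \cite[\S3.4.1]{BS25} predicts that each factor has a spectral gap on $L^2(Y,V)$ whenever no non-zero subrepresentation of the unitary representation $V$ extends to $G$. It fails for the lattice $\Gamma$ above.

The group $\Lambda=\Gamma\cap(G_1\times\SL_2(\bbZ_\ell))$ is a free cocompact lattice in $G_1$. Choose unitary characters $\chi_n\to1$ of $\Lambda$ of infinite order, and put $V=\bigoplus_n\Ind_\Lambda^\Gamma\chi_n$. As a $G_1$-module, $L^2(Y,V)$ contains $\bigoplus_n\Ind_\Lambda^{G_1}\chi_n$. So it has no spectral gap.

Since $\Gamma$ commensurates $\Lambda$, the restriction $V|_\Lambda$ is a sum of finite dimensional irreducible representations with infinite image. A non-zero subrepresentation extending to $G$ would contain one of them. By the Howe--Moore theorem, $G_1$ would fix it pointwise. Then $\Lambda$ would act on it continuously through a profinite group, hence with finite image, which is impossible.

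This example explains why Theorem~\ref{thm:G} has to allow one factor without a spectral gap.
\end{remark}

\end{document}
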